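\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{questions}[theorem]{Questions}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Bd}{\mathcal{B}}
\newcommand{\Code}{\mathcal{C}}
\newcommand{\inv}{^{-1}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\rcrs}{A\rtimes_{\alpha,r}\GG}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gir}{girth}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Exactness via Schur multipliers]{Exactness of Crossed Products via Schur multipliers: \'etale groupoids and locally compact groups}
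\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McKee and Turowska characterised exactness of the reduced crossed product of a unital $C^*$-algebra $A$ by a discrete group in terms of Schur $A$-multipliers. We extend their theorem to all Hausdorff \'etale groupoids. As a consequence, a second countable \'etale groupoid with exact reduced $C^*$-algebra is strongly amenable at infinity, with no assumption of inner amenability. We also show that the theorem fails for locally compact groups, by constructing a non-exact locally compact group whose reduced $C^*$-algebra is exact. This settles the problem of Kirchberg and Wassermann.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
By a theorem of Ozawa \cite{Oza}, the reduced $C^*$-algebra of a discrete group is exact precisely when the constant function $1$ can be approximated, uniformly on strips, by positive Schur multipliers supported on strips. McKee--Turowska \cite[Theorem 3.3]{MT} used the Schur $A$-multipliers of \cite{MTT} to obtain a similar characterisation for the reduced crossed product of a unital $C^*$-algebra by a discrete group. Discrete groups sit inside two larger classes for which such a statement makes sense, the \'etale groupoids and the locally compact groups, and for both it has been open even with trivial coefficients. In this paper we prove it for the first class and disprove it for the second.

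For a second countable \'etale groupoid, the existence of continuous positive multipliers of this kind is equivalent to strong amenability at infinity. Anantharaman-Delaroche \cite{AD16} derived it from exactness of the reduced $C^*$-algebra when the groupoid is inner amenable, and left the general case open. Buss--Kranz \cite{BK} recently found \'etale groupoids which are not inner amenable, so a different argument is needed. The closest result without that hypothesis is due to Nishikawa \cite{Nis}: a family of partial translations of a set generates an exact $C^*$-algebra if and only if it generates a coarse structure with property~(A). For ample groupoids this provides scalar multipliers, but not continuous ones. We treat arbitrary Hausdorff \'etale groupoids, allow coefficients, and obtain continuous scalar multipliers whenever the groupoid is $\sigma$-compact.

A locally compact group $G$ is called exact if its reduced crossed product functor preserves short exact sequences. For second countable groups this is equivalent to amenability at infinity \cite{AD02,BCL}. It implies that $C^*_r(G)$ is exact, and Kirchberg--Wassermann \cite{KWa} proved the converse for discrete groups. The converse is also known under an inner amenability assumption \cite{AD02} and when $C^*_r(G)$ has a tracial state \cite{Man}. Cave--Zacharias \cite{CZ} reduced the general problem to unimodular totally disconnected groups. We construct a counterexample in that class: it is the isometry group of a graphical small cancellation group.

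Section~\ref{sec:prelims} sets up crossed products and multipliers for groupoids. Section~\ref{sec:exact} contains the extension of the McKee--Turowska theorem (Theorem~\ref{th:main}), from which we deduce that the usual notions of exactness for \'etale groupoids coincide. The counterexample (Theorem~\ref{th:lc}) occupies Section~\ref{sec:lc}, and we close with two questions.

\section{Preliminaries}\label{sec:prelims}

\noindent
In what follows $\GG$ is a locally compact Hausdorff \'etale groupoid with unit space $\GG^0$, range and source maps $r$ and $s$, and fibres $\GG_x=s\inv(x)$. Tensor products of $C^*$-algebras are minimal, and u.c.p.\ stands for unital completely positive. Our reference for exactness and completely bounded maps is \cite{BO}. We shall use the following standard criterion twice.

\begin{lemma}\label{le:crit}
Let $B\subseteq\Bd(\KK)$ be a $C^*$-algebra. Suppose that the inclusion is the point-norm limit of maps $\Phi_i$ with $\sup_i\|\Phi_i\|_\cb<\infty$, and that each $\Phi_i$ is a composition of completely bounded maps $B\to C_i\to\Bd(\KK)$ with $C_i$ a nuclear $C^*$-algebra. Then $B$ is exact.
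\end{lemma}

\begin{proof}
Let $J$ be an ideal of a $C^*$-algebra $D$ and let $z\in B\otimes D$ vanish in $B\otimes(D/J)$. The image of $z$ in $C_i\otimes D$ lies in $C_i\otimes J$, so $z=\lim_i(\Phi_i\otimes\mathrm{id})(z)$ lies in $\Bd(\KK)\otimes J$. Multiplying by an approximate unit of $J$ gives $z\in B\otimes J$.
\end{proof}

\subsection{Dynamical Systems}

A dynamical system $(A,\GG,\alpha)$ consists of a $C_0(\GG^0)$-algebra $A$, with fibres $A_x$, and a continuous action of $\GG$ on the associated upper semicontinuous bundle by isomorphisms $\alpha_g:A_{s(g)}\to A_{r(g)}$. As in \cite{MT}, the coefficients are assumed to be unital. Here this means that each $A_x$ is non-zero and unital and that the section $x\mapsto 1_{A_x}$ is continuous.

Fix faithful unital representations $A_x\subseteq\Bd(\HH_x)$ and put $\KK=\bigoplus_x\ell^2(\GG_x,\HH_x)$. We describe operators preserving this decomposition by matrices indexed by the pairs $(g,h)$ with $s(g)=s(h)$. An element $a\in A$ acts as the diagonal matrix with entries
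\[
 a[g]:=\alpha_g\inv\big(a(r(g))\big)\in A_{s(g)},
\]
and $u\in C_c(\GG)$ acts as the matrix $(u(gh\inv))_{g,h}$. The \emph{reduced crossed product} $\rcrs$ is the closed linear span of the products $au$. It contains $A$ and $C^*_r(\GG)$. When $A=C_0(\GG^0)$ it equals $C^*_r(\GG)$, and we may take $\KK=\ell^2(\GG)$.

For $F\subseteq\GG$ let $\Delta_F=\{(g,h): s(g)=s(h),\ gh\inv\in F\}$. We call $\Delta_F$ a \emph{strip} if $F$ is compact. In that case $F$ is covered by some finite number $m$ of bisections, so $\Delta_F$ has at most $m$ points in each row and column. Hence any operator matrix $T$ supported on $\Delta_F$ satisfies
\begin{equation}\label{eq:strip}
 \|T\|\le m\sup_{g,h}\|T_{g,h}\|.
\end{equation}

\subsection{Multipliers}

A \emph{Schur $A$-multiplier} on $\GG$ is a family of maps $\varphi(g,h):A_x\to\Bd(\HH_x)$, for $x\in\GG^0$ and $g,h\in\GG_x$, of the form
\[
 \varphi(g,h)(a)=V(g)^*\rho_x(a)W(h),
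\]
where $\rho_x$ is a representation of $A_x$ and the operators $V(g)$, $W(h)$ are uniformly bounded. Its norm $\|\varphi\|_\Sch$ is the infimum of $\sup_g\|V(g)\|\sup_h\|W(h)\|$ over such expressions, and it is \emph{positive} if one can take $V=W$. By \cite[Theorem 2.6]{MTT} this agrees on each fibre with the notion used in \cite{MT}. Applying $\varphi$ entrywise gives a map $S_\varphi:\rcrs\to\Bd(\KK)$ with $\|S_\varphi\|_\cb\le\|\varphi\|_\Sch$.

\section{Exactness for \'Etale Groupoids}\label{sec:exact}

\noindent
The next definition is modelled on \cite[Definition 3.1]{MT}.

\begin{definition}\label{de:exact}
The system $(A,\GG,\alpha)$ is \emph{exact} if there is a net $(\varphi_i)_i$ of Schur $A$-multipliers on $\GG$ such that
\begin{enumerate}[i.]
\item $\sup_i\|\varphi_i\|_\Sch<\infty$;
\item each $\varphi_i$ is supported on a strip;
\item $\|\varphi_i(g,h)(a[g])-a[g]\|\to0$ uniformly on every strip, for each $a\in A$;
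\item $\sup_{g,h}\operatorname{rank}\varphi_i(g,h)<\infty$ for each $i$.
\end{enumerate}
\end{definition}

\begin{remark}\label{re:group}
For a discrete group the first three conditions are those of \cite{MT}. The fourth condition there is stronger, since it asks that $S_{\varphi_i}$ have finite rank on each diagonal. We shall see that, for groups, the multipliers we construct have this stronger property. Thus Theorem~\ref{th:main} contains \cite[Theorem 3.3]{MT}.
\end{remark}

\begin{theorem}\label{th:main}
Let $(A,\GG,\alpha)$ be a dynamical system as in Section~\ref{sec:prelims}. The following are equivalent:
\begin{enumerate}[i.]
\item $(A,\GG,\alpha)$ is exact;
\item $\rcrs$ is exact;
\item $A$ and $C^*_r(\GG)$ are exact.
\end{enumerate}
The multipliers in (i) can be chosen positive and of norm at most $1$. If $\GG$ is $\sigma$-compact, these conditions are also equivalent to:
\begin{enumerate}[i.]
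\setcounter{enumi}{3}
\item $A$ is exact, and there is a net of continuous positive definite kernels $k_i:\Delta_\GG\to[0,1]$, each supported on a strip, which converges to $1$ uniformly on strips.
\end{enumerate}
\end{theorem}

The proof rests on three lemmas. The first is a groupoid version of Nishikawa's theorem \cite{Nis}. Since $C^*_r(\GG)$ need not be generated by partial translations we give a direct argument, which differs from his and does not use ghost operators. Call a compact set $R\subseteq\GG$ \emph{symmetric} if $R=R\inv\supseteq r(R)$. Every compact set is contained in a symmetric one.

\begin{lemma}\label{le:vectors}
Suppose that $C^*_r(\GG)$ is exact. Let $R$ be a symmetric compact set, $Y=r\inv(r(R))$ and $\epsilon>0$. There are a compact set $F$ and non-negative unit vectors $\xi_g\in\ell^2(Y)$, $g\in Y$, such that $\xi_g(p)=0$ unless $(g,p)\in\Delta_F$, and $\|\xi_g-\xi_h\|\le\epsilon$ for $(g,h)\in\Delta_R$.
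\end{lemma}

\begin{proof}
Choose $u_1,\dots,u_m\in C_c(\GG)$, with values in $[0,1]$ and supported in open bisections, such that at each point of $R$ one of them equals $1$. These are contractions on $\ell^2(\GG)$, and for each $(g,h)\in\Delta_R$ there is $j$ with $u_j\delta_h=\delta_g$. Let $0<\tau<1$. By exactness there are u.c.p.\ maps $\phi:C^*_r(\GG)+\CC1\to M_n$ and $\psi:M_n\to\Bd(\ell^2(\GG))$ with $\|\psi\phi(u_j)-u_j\|\le\tau$ for all $j$. Stinespring's theorem gives a Hilbert space $\LL$ and an orthonormal family $(v_g)_g$ of Hilbert--Schmidt operators $\LL\to\CC^n$ such that
\[
 \langle\psi(w)\delta_h,\delta_g\rangle=\langle wv_h,v_g\rangle,\qquad w\in M_n.
\]
The positive operators $d_g=v_g^*v_g$ have trace $1$ and rank at most $n$, and $\sum_g d_g\le n1$ by Bessel's inequality.

Let $(g,h)\in\Delta_R$, take $j$ as above and put $w=\phi(u_j)$. Then $\operatorname{Re}\langle wv_h,v_g\rangle\ge1-\tau$. Hence $\|wv_h-v_g\|_2^2\le2\tau$, and the positive operator $d_h-(wv_h)^*wv_h$ has trace at most $2\tau$. By the Powers--St{\o}rmer inequality,
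\[
 \|d_g^{1/2}-d_h^{1/2}\|_2^2\le\|d_g-d_h\|_1\le2\tau+2\sqrt{2\tau}\le5\sqrt\tau .
\]
So the positive definite kernel $t(g,h)=\big(\Tr(d_g^{1/2}d_h^{1/2})\big)^2$ on $Y\times Y$ equals $1$ on the diagonal and is at least $1-5\sqrt\tau$ on $\Delta_R$. The bound on the rank gives $0\le t(g,h)\le n\Tr(d_gd_h)$, whence $\sum_ht(g,h)\le n^2$.

Thus $t$ is the matrix of a bounded positive operator $T$ on $\ell^2(Y)$. The unit vectors $\zeta_g=|T^{1/2}\delta_g|$ satisfy $\|\zeta_g-\zeta_h\|^2\le10\sqrt\tau$ on $\Delta_R$. Choose a real polynomial $P$ with $\|P(T)-T^{1/2}\|\le\tau$. The absolute row and column sums of $P(T)$ are bounded by some $C$. Put
\[
 \eta_g(p)=\max\big\{|P(T)_{p,g}|-\tau^2/C,\ 0\big\}.
\]
Then $\|\eta_g-\zeta_g\|\le2\tau$, and each set $Y_p=\{g:\eta_g(p)\ne0\}$ has at most $N=\lceil C^2/\tau^2\rceil$ elements. Taking $\tau$ small and normalising, we may assume that the $\eta_g$ are unit vectors with $\|\eta_g-\eta_h\|\le\epsilon$ on $\Delta_R$.

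Regard $\Delta_R$ as the edge set of a graph on $Y$, and choose a base point in every connected component of the subgraph induced on $Y_p$. For $g\in Y_p$ let $b(p,g)$ be the base point of the component of $g$. Then $(g,b(p,g))\in\Delta_F$, where $F=R^N$. Define
\[
 \xi_g(b)=\Big(\sum_{p\,:\,b(p,g)=b}\eta_g(p)^2\Big)^{1/2}.
\]
If $(g,h)\in\Delta_R$ then $b(p,g)=b(p,h)$ whenever both are defined. The triangle inequality therefore gives $\|\xi_g-\xi_h\|\le\|\eta_g-\eta_h\|$.
\end{proof}

The second lemma says that the fibres of an exact algebra are uniformly exact.

\begin{lemma}\label{le:fibres}
Suppose that $A$ is exact, $\mathcal F\subseteq A$ is finite and $\epsilon>0$. There are u.c.p.\ maps $\theta_x:A_x\to\Bd(\HH_x)$, $x\in\GG^0$, of uniformly bounded rank, such that $\|\theta_x(a(x))-a(x)\|\le\epsilon$ for all $a\in\mathcal F$.
\end{lemma}

\begin{proof}
Otherwise, for each $k\in\mathbb N$ there is a point $x_k$ at which no such map has rank at most $k$. Let $\pi_k:\tilde A\to A_{x_k}$ be the quotient map from the unitisation. Fix a free ultrafilter on $\mathbb N$, along which all limits will be taken. Let $\pi$ be the induced homomorphism from $\tilde A$ to the ultraproduct of the $A_{x_k}$, and represent $Q=\pi(\tilde A)$ faithfully and unitally on a Hilbert space $\LL$. Let $E\subseteq Q$ be the operator system generated by $\pi(\mathcal F)$.

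Quotients of exact $C^*$-algebras are exact, and the quotient maps have u.c.p.\ lifts on finite-dimensional operator systems \cite[Chapter 9]{BO}. So there are a u.c.p.\ lift $\sigma:E\to\tilde A$ and u.c.p.\ maps $\phi:Q\to M_n$, $\psi:M_n\to\Bd(\LL)$ with $\|\psi\phi(e)-e\|\le\epsilon/2$ for $e\in\pi(\mathcal F)$. Put $\sigma_k=\pi_k\sigma$. Then $\|\sigma_k(\pi(a))-\pi_k(a)\|\to0$ for $a\in\mathcal F$. Also $\|(\mathrm{id}\otimes\sigma_k)(e)\|\to\|e\|$ for $e\in M_n(E)$, uniformly on the unit sphere by compactness.

By Smith's lemma, the unital self-adjoint maps $\phi\sigma_k\inv:\sigma_k(E)\to M_n$ have cb norms tending to $1$. A unital self-adjoint map into $M_n$ of cb norm $1+\tau$ is within $2\tau$ of a u.c.p.\ map \cite[Appendix B]{BO}. Using Arveson's theorem we obtain u.c.p.\ maps $\phi_k:A_{x_k}\to M_n$ with $\phi_k\sigma_k\to\phi$ on $E$, and u.c.p.\ extensions $\tilde\sigma_k:\Bd(\LL)\to\Bd(\HH_{x_k})$ of $\sigma_k$. The maps $\tilde\sigma_k\psi\phi_k$ have rank at most $n^2$ and satisfy the required estimate for infinitely many $k$, a contradiction.
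\end{proof}

The third lemma passes from arbitrary kernels to continuous ones.

\begin{lemma}\label{le:cont}
Suppose that $\GG$ is $\sigma$-compact and $C^*_r(\GG)$ is exact. For every symmetric compact set $R$ and $0<\epsilon<1/3$ there is a continuous positive definite kernel $\Delta_\GG\to[0,1]$ which is supported on a strip and is at least $1-3\epsilon$ on $\Delta_R$.
\end{lemma}

\begin{proof}
Take $F$ and $(\xi_g)_{g\in Y}$ from Lemma~\ref{le:vectors}, and put $\xi_g=\delta_g$ for $g\notin Y$. Let $O$ be the union of $\GG^0$ and a relatively compact open neighbourhood of $FF\inv$. A kernel on a set $C\subseteq\GG$ will mean a function on $\Delta_\GG\cap(C\times C)$. Call it \emph{admissible} if it is positive definite, takes values in $[0,1]$, vanishes off $\Delta_O$ and is at least $1-\epsilon$ on $\Delta_R$. The kernel $\langle\xi_g,\xi_h\rangle$ is admissible on $\GG$.

We first show that every compact set $C$ carries a continuous admissible kernel. Let $x\in s(C)$, write $C\cap\GG_x=\{g_1,\dots,g_m\}$, and choose disjoint open bisections $U_i\ni g_i$. For $y$ near $x$ let $g_i(y)$ be the element of $U_i$ with source $y$. Since $C$ is compact, $R$ is closed and $O$ is open, $x$ has a neighbourhood $N$ such that for $y\in N$:
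\begin{itemize}
\item $C\cap\GG_y\subseteq\{g_1(y),\dots,g_m(y)\}$;
\item $g_i(y)g_j(y)\inv\notin R$ whenever $g_ig_j\inv\notin R$;
\item $g_i(y)g_j(y)\inv\in O$ whenever $g_ig_j\inv\in O$.
\end{itemize}
Then $(g_i(y),g_j(y))\mapsto\langle\xi_{g_i},\xi_{g_j}\rangle$ is a locally constant admissible kernel on $C\cap s\inv(N)$. Patch these kernels by a finite partition of unity on $s(C)$, composed with $s$. On each fibre this is a convex combination, so the result is admissible.

Next choose compact sets $C_m$ covering $\GG$ with $C_m\cup RC_m\subseteq\operatorname{int}C_{m+1}$, and continuous functions $f_m:\GG\to[0,1]$ equal to $0$ on $C_m$ and to $1$ off $C_{m+1}$. The function $\ell=\frac\epsilon2\sum_mf_m$ is continuous and proper, and $|\ell(g)-\ell(h)|\le\epsilon$ on $\Delta_R$. For integers $j\ge0$ let $c_j(g)=\cos\big(\frac\pi2(\ell(g)-j)\big)$ if $|\ell(g)-j|\le1$, and $c_j(g)=0$ otherwise. Then $\sum_jc_j^2=1$, and $\sum_jc_j(g)c_j(h)\ge1-2\epsilon^2$ on $\Delta_R$.

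Let $k_j$ be a continuous admissible kernel on the compact set $\{\ell\le j+2\}$, and let $f\in C_c(\GG^0)$ take values in $[0,1]$ and equal $1$ on $r(R)$. The locally finite sum
\[
 k(g,h)=f(r(g))f(r(h))\sum_jc_j(g)c_j(h)k_j(g,h)
\]
has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
(i)$\implies$(ii) Conditions (i) and (iii) of Definition~\ref{de:exact}, together with \eqref{eq:strip}, give $S_{\varphi_i}(T)\to T$, first for $T=au$ and then for all $T\in\rcrs$. Fix $i$, and suppose that $\varphi_i$ is supported on the strip $\Delta_F$ and has ranks at most $N$. Using an Auerbach basis of each range, write
\[
 \varphi_i(g,h)=\sum_{k=1}^N\omega_{g,h,k}(\cdot)\,y_{g,h,k},\qquad
 \|\omega_{g,h,k}\|\le\|\varphi_i\|_\Sch,\quad\|y_{g,h,k}\|\le1 .
\]
Then $S_{\varphi_i}$ factors through $\ell^\infty(\Delta_F\times\{1,\dots,N\})$ by the maps
\[
 T\mapsto\big(\omega_{g,h,k}(T_{g,h})\big)_{g,h,k},\qquad
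 c\mapsto\Big(\sum_kc(g,h,k)\,y_{g,h,k}\Big)_{g,h}.
\]
The first is a bounded map into a commutative $C^*$-algebra, so it is completely bounded. The second is completely bounded by \eqref{eq:strip}. Now apply Lemma~\ref{le:crit}.

(ii)$\implies$(iii) Exactness passes to subalgebras.

(iii)$\implies$(i) Fix a symmetric compact set $R$, a finite set $\mathcal F\subseteq A$ and $\epsilon>0$. Take $F$ and $(\xi_g)_g$ from Lemma~\ref{le:vectors}, this time with $\xi_g=0$ for $g\notin Y$. Choose finitely many $u_j\in C_c(\GG)$, supported in open bisections, such that at each point of $F$ one of them equals $1$. If $u_j(t)=1$ then $a[t]=(u_j^*au_j)(s(t))$. Applying Lemma~\ref{le:fibres} to the elements $u_j^*au_j\in A$ we obtain maps $\theta_x$ with
\[
 \|\theta_{s(t)}(a[t])-a[t]\|\le\epsilon,\qquad t\in F,\ a\in\mathcal F .
\]
For $p\in\GG$ extend $\alpha_p\inv$ to a u.c.p.\ map $\beta_p:\Bd(\HH_{r(p)})\to\Bd(\HH_{s(p)})$, and define
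\[
 \varphi(g,h)=\sum_{p\in\GG_{s(g)}}\xi_g(p)\xi_h(p)\;\beta_p\circ\theta_{r(p)}\circ\alpha_p .
\]
The direct sum of Stinespring dilations of the maps $\beta_p\theta_{r(p)}\alpha_p$ shows that $\varphi$ is a positive Schur $A$-multiplier of norm at most $1$. It is supported on $\Delta_{FF\inv}$. Its ranks are bounded, because the number of non-zero terms in the sum is bounded. If $\xi_g(p)\ne0$ then $\alpha_p(a[g])=a[gp\inv]$ with $gp\inv\in F$, and so
\[
 \|\varphi(g,h)(a[g])-a[g]\|\le\epsilon+\epsilon\|a\|,\qquad (g,h)\in\Delta_R,\ a\in\mathcal F.
\]
These multipliers, indexed by $(R,\mathcal F,\epsilon)$, form the required net. If $\GG$ is a group then all the elements $\varphi(g,h)(a[g])$ depend linearly on the finite family $(\theta_e(a[t]))_{t\in F}$, which justifies Remark~\ref{re:group}.

Finally, (iii)$\implies$(iv) is Lemma~\ref{le:cont}, and (iv)$\implies$(iii) follows from (i)$\implies$(ii) applied to the coefficient algebra $C_0(\GG^0)$.
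\end{proof}

Recall from \cite{AD16} that $\GG$ is \emph{amenable at infinity} if it acts amenably on a locally compact space whose anchor map is proper and surjective. It is \emph{strongly} amenable at infinity if the anchor map can also be required to have a continuous section. It is \emph{KW-exact} if its reduced crossed product functor preserves short exact sequences. The following was proved in \cite{AD16} for inner amenable groupoids.

\begin{corollary}
For a second countable Hausdorff \'etale groupoid $\GG$ the following are equivalent:
\begin{enumerate}[i.]
\item $\GG$ is strongly amenable at infinity;
\item $\GG$ is amenable at infinity;
\item $\GG$ is KW-exact;
\item $C^*_r(\GG)$ is exact.
\end{enumerate}
\end{corollary}

\begin{proof}
It is shown in \cite{AD16}, without inner amenability, that each condition implies the next, and that (i) is equivalent to the existence of bounded continuous positive definite kernels, supported on strips, which converge to $1$ uniformly on strips. (Range fibres are used there; inversion interchanges the two conventions.) Theorem~\ref{th:main} therefore gives (iv)$\implies$(i).
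\end{proof}

\section{Exactness for Locally Compact Groups}\label{sec:lc}

\noindent
We now show that discreteness of the fibres cannot be dropped from Theorem~\ref{th:main}.

\begin{theorem}\label{th:lc}
There is a second countable, compactly generated, unimodular, totally disconnected locally compact group $G$ such that $C^*_r(G)$ is exact and $G$ has a non-exact cocompact lattice $\Lambda$. In particular $G$ is not exact.
\end{theorem}

The Cayley graph of $\Lambda$ will contain $4$-regular graphs of large girth, which rules out exactness. We shall arrange that the orbits of vertex stabilisers in its isometry group $G$ grow, along these subgraphs, much faster than the subgraphs do. This prevents the subgraphs from contributing to the norms of $G$-invariant operators.

\subsection{Small Cancellation}

Consider a disjoint union of finite connected graphs, each containing a cycle, whose edges are oriented and labelled by a finite alphabet. A \emph{piece} is a non-backtracking path whose label is also read along a second path, that path not being the image of the first under a label-preserving automorphism of the union. Put $\lambda=10^{-3}$. We say that the labelling satisfies (SC) if non-backtracking paths have freely reduced labels and every piece in a component $\Theta$ is shorter than $\lambda\gir\Theta$.

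The associated group is generated by the alphabet, with the labels of closed paths as relations. Let $X$ be its Cayley graph, $o$ the identity vertex and $|x|=d(o,x)$. A \emph{relator} is the image of a component under a label-preserving map to $X$. In this subsection we assume (SC), and we use the following facts \cite[Section 2]{GS}.
\begin{itemize}
\item Components embed isometrically in $X$, and relators are convex. A non-backtracking path lying in two distinct relators is a piece.
\item Every closed path bounds a van Kampen diagram in which each face is a simple cycle in a relator and each interior arc is a piece. We use only such diagrams.
\item (Strebel's formula.) In a disc diagram with at least two faces,
$\sum_\Pi\big(6-2e(\Pi)-i(\Pi)\big)\ge6$,
where $e(\Pi)$ and $i(\Pi)$ count the maximal exterior and interior arcs of the face $\Pi$.
\end{itemize}
Note that a geodesic contains at most half of the edges of any simple cycle. Note also that, in a diagram for a geodesic triangle, every edge of a side lies on another side or on a face. The first lemma is a version of known facts about triangles and projections; compare \cite{GS,ACGH}. An \emph{entry point} of a relator $\Theta$ is the first vertex in $\Theta$ of some geodesic starting at $o$. A vertex of $\Theta$ nearest to $o$ is an example.

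\begin{lemma}\label{le:triangle}
\begin{enumerate}[i.]
\item In a diagram for a geodesic triangle, a face lying in a relator $\Theta$ has at most $\frac1{100}\gir\Theta$ interior edges.
\item A geodesic joining two distinct entry points of a relator is a piece.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Pass to the disc component containing the face. Its boundary consists of at most three geodesics, and we may assume that it has at least two faces. A face with a positive term in Strebel's formula has $e\le1$ and $i\le5$. It therefore has an exterior arc longer than half its perimeter, and this arc must contain a corner in its interior. So at most three terms are positive, and each is at most $3$. Hence every term is at least $-3$, and every face has at most nine interior arcs. These are pieces, and $9\lambda<1/100$.

(ii) Let $\alpha,\beta$ be geodesics from $o$ which meet $\Theta$ only in their distinct endpoints, and let $\gamma\subseteq\Theta$ be a geodesic between those endpoints. In a diagram for this triangle each edge of $\gamma$ lies on a face. By (i) such a face has an edge on $\alpha\cup\beta$, so its relator $\Theta'$ differs from $\Theta$. Thus $\gamma\cap\Theta'$ is a piece, and by (i) again the face has edges on both $\alpha$ and $\beta$. By planarity at most one face has edges on all three sides. Hence $\gamma\subseteq\Theta\cap\Theta'$.
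\end{proof}

Let $\kappa$ be the degree of $X$, so that a ball of radius $j$ has at most $\kappa^{j+1}$ vertices.

\begin{lemma}\label{le:partition}
Let $\delta\le r$ be positive integers. Suppose that every relator is either \emph{small}, of diameter at most $\delta$, or \emph{large}, of girth at least $10^4r$. The vertices of $X$ can be partitioned so that
\begin{enumerate}[i.]
\item each part lies within distance $4r$ of a single vertex or of a single large relator;
\item each set of diameter at most $r$ meets at most $3\kappa^{2\delta+1}$ parts.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that $u$ is \emph{deep} in a large relator $\Theta$ if $u\in\Theta$ and $|u|\ge d(o,\Theta)+\frac14\gir\Theta$. We claim that if $u$ is deep in $\Theta$, $v$ is deep in $\Theta'$ and $d(u,v)\le9r$, then $\Theta=\Theta'$.

Assume $g:=\gir\Theta\le\gir\Theta'$, and note that $d(u,v)\le g/1000$. Take geodesics $\alpha,\beta$ from $o$ to $u,v$, and a diagram for the triangle they form with a geodesic $[u,v]$. By Lemma~\ref{le:triangle}(ii) and convexity, $\alpha(t)\in\Theta$ and $\beta(t)\in\Theta'$ whenever $t\ge|u|-g/5$. If $\alpha$ and $\beta$ agree for $|u|-g/7\le t\le|u|-g/20$, then $\Theta$ and $\Theta'$ share a path which is too long to be a piece, and the claim follows.

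Otherwise some $z=\alpha(t)$ in this range is not on $\beta$. As $d(z,[u,v])\ge g/22$, the vertex $z$ lies on a face, whose boundary is a cycle $C$ in a relator $\Theta''$. If $C$ meets $[u,v]$ then $|C|\ge g/11$, so in any case at most $|C|/90$ of its edges lie on $[u,v]$. By Lemma~\ref{le:triangle}(i), at least $|C|/3$ of them lie on $\alpha$. Thus $\alpha\cap\Theta''$ is a segment through $z$ of length at least $\frac13\gir\Theta''$, while $\alpha\cap\Theta$ extends at least $g/20$ on both sides of $z$. Their overlap is too long to be a piece, so $\Theta''=\Theta$.

Now $C$ contains $z$ and also a vertex at distance at most $|u|-g/3$ from $o$. For each integer $t$ with $|u|-g/5\le t\le|u|-g/7-1$, it therefore has two edges joining the spheres of radii $t$ and $t+1$ about $o$, and one of these is not on $\alpha$. There are at least $g/20$ such integers, and at most $g/100+g/1000$ edges of $C$ lie off $\alpha\cup\beta$. So more than $\lambda g$ edges of $\beta$ lie in $\Theta\cap\Theta'$, and the claim follows by convexity.

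For each vertex $x$ choose a geodesic $\gamma_x$ from $o$ to $x$, and let $x'$ be the vertex on it with
\[
 |x'|=r\max\{\lfloor|x|/r\rfloor-3,\ 0\}.
\]
Then $d(x,x')<4r$, and $d(x,x')\ge3r$ unless $x'=o$. Assign to $x$ the large relator in which $x'$ is deep, if there is one, and the vertex $x'$ otherwise. The fibres of this assignment form a partition satisfying (i).

On a set of diameter at most $r$, at most one relator is assigned, by the claim, and $|x'|$ takes at most two values. For (ii) it is thus enough to prove that $d(x',y')\le2\delta$ whenever $d(x,y)\le r$, $|x'|=|y'|>0$ and $x'$ is not deep in any large relator. We may assume $x'\ne y'$. Since $d(x',[x,y])\ge2r$, the vertex $x'$ lies on a face of a diagram for the triangle $\gamma_x,\gamma_y,[x,y]$. Let $\Theta$ be the relator of this face and $g$ its girth. If $\Theta$ were large, at least $g/2-g/100-r\ge g/3$ edges of the face would lie on $\gamma_x$. This would give $d(o,\Theta)\le|x|-g/3\le|x'|-g/4$, making $x'$ deep. So $\Theta$ is small. The face then misses $[x,y]$, and by Lemma~\ref{le:triangle}(i) it contains a vertex $w$ of $\gamma_y$. We have $d(x',w)\le\delta$ and $d(w,y')=\big||w|-|x'|\big|\le\delta$.
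\end{proof}

\subsection{The Construction}

Take finite connected $4$-regular graphs $B_n$ with girth tending to infinity and diameter bounded by a constant multiple of the girth, for instance the standard Cayley graphs of the groups $\mathrm{SL}_2(\mathbb Z/p)$. Fix $b\ge4$ with $|V(B_n)|\le b^{\gir B_n}$ for all $n$. By Osajda's theorem \cite[Theorem 1]{Osa}, after passing to a subsequence we can label these graphs by a finite alphabet $S$ with the following two properties. Non-backtracking paths have freely reduced labels, and the label of such a path in $B_n$ of length at least $\lambda\gir B_n$ is read along no other path in $\bigsqcup_mB_m$.

Fix a vector space $\Omega$ over $\mathbb F_2$ of finite cardinality $q\ge16b$. As in Arzhantseva--Osajda \cite{AO} we shall pass to finite covers of the $B_n$, but we also equip the covers with linear codes. The probabilistic argument uses step-by-step exposure in the manner of Broder--Shamir \cite{BS}.

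\begin{lemma}\label{le:code}
For all large $n$ there are a finite connected normal cover $\Theta_n\to B_n$ and a linear subspace $\Code_n\subseteq\Omega^{E(\Theta_n)}$, invariant under deck transformations, such that
\begin{enumerate}[i.]
\item for every subtree $J\subseteq\Theta_n$ of intrinsic diameter less than $\gir B_n$, the restriction map $\Code_n\to\Omega^{E(J)}$ is onto;
\item no non-zero element of $\Code_n$ vanishes along a non-backtracking path of length at least $\lambda\gir\Theta_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $B=B_n$ and $g=\gir B$. Attach a copy $W_x$ of $\mathbb F_2^N$ to each vertex $x$. For each edge $e$, oriented from $x$ to $y$, choose an isomorphism $M_e:W_x\to W_y$ and a linear map $f_e:W_x\to\Omega$, all uniformly and independently. The maps $M_e^{\pm1}$ transport a vector $v_0$ along a path $e_1e_2\cdots$, giving vectors $v_1,v_2,\dots$. The \emph{output} of a step across $e$ is the value of $f_e$ on the transported vector at the initial vertex of the oriented edge $e$.

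Call a pair consisting of a non-backtracking path $e_1\cdots e_j$ and a starting vector $v_0\ne0$ \emph{bad} if $v_0,\dots,v_{j-1}$ are linearly independent in $\bigoplus_xW_x$, the vector $v_j$ lies in their span, and the first $j-1$ outputs vanish. Such a path revisits a vertex, so $j\ge g$.

Fix a path and $v_0$, and condition on values of $v_1,\dots,v_{j-1}$ for which $v_0,\dots,v_{j-1}$ are independent. As the path does not backtrack, this prescribes the transport across $e_j$ only on the span of some of $v_0,\dots,v_{j-2}$. So $v_j$ is uniformly distributed on the complement of a proper subspace, and it lies in the span of its predecessors with probability at most $2^{j+1-N}$. Given all the $M_e$, the first $j-1$ outputs are independent and uniform, since each $f_e$ is evaluated on linearly independent vectors. The expected number of bad pairs is therefore at most
\[
 \sum_{j\ge g}b^g4^j\cdot2^N\cdot2^{j+1-N}q^{1-j}
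 =2q\,b^g\sum_{j\ge g}(8/q)^j\le4q\,2^{-g}.
\]
For large $n$ this is less than $1/2$, whatever the value of $N$.

For each of the finitely many subtrees $J$ of $B$, and a vertex $x$ of $J$, the outputs define a uniformly distributed linear map $W_x\to\Omega^{E(J)}$. It is onto with probability tending to $1$ as $N\to\infty$. We can therefore fix $N$, $(M_e)_e$ and $(f_e)_e$ so that all these maps are onto and there are no bad pairs. In particular, no non-zero vector has zero output all along a non-backtracking path of length $\ell=N|V(B)|$.

Since $\pi_1(B)$ is residually finite, $B$ has a finite connected normal cover $\Theta_n$, of girth greater than $\ell/\lambda$, on which transport around closed paths is trivial. Let $\Code_n$ consist of the outputs of the transport-invariant sections over $\Theta_n$. This space is invariant under deck transformations and satisfies (ii). It satisfies (i) because the subtrees in question project injectively to $B$.
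\end{proof}

Passing to a further subsequence, we assume that the lemma holds for every $n$ and that
\begin{equation}\label{eq:sparse}
 \gir B_m\ge10^4n^3\delta_n\quad\text{for }m>n,\qquad\text{where }\delta_n=\max_{k\le n}\diam\Theta_k .
\end{equation}
Give $\Theta_n$ the labelling pulled back from $B_n$, and let $Y$ be the Cayley graph of the group associated to $\bigsqcup_n\Theta_n$. For $c\in\Code_n$ let $(\Theta_n,c)$ be the graph $\Theta_n$ labelled by $S\times\Omega$, the second coordinate being given by $c$. Define $\Lambda$ to be the group associated to
\[
 \bigsqcup_n\ \bigsqcup_{c\in\Code_n}(\Theta_n,c),
\]
and from now on let $X$ be its Cayley graph. A relator of $X$ or $Y$ has \emph{type} $n$ if it comes from $\Theta_n$.

Both labellings satisfy (SC). Indeed, let $p$ be a non-backtracking path in $\Theta_n$ of length at least $\lambda\gir B_n$. Any path with the same $S$-label has the same projection to $B_n$, so it equals $\tau p$ for a deck transformation $\tau$. Thus the pieces of the first labelling in $\Theta_n$ are shorter than $\lambda\gir B_n$, and its label-preserving isomorphisms between components are deck transformations. Now suppose that $p$ has length at least $\lambda\gir\Theta_n$, and that its label in $(\Theta_n,c)$ agrees with that of $\tau p$ in $(\Theta_n,c')$. Then $c=c'\circ\tau$ by Lemma~\ref{le:code}(ii), so $\tau$ is a label-preserving isomorphism between these components. Hence $p$ is not a piece for the second labelling.

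Let $G$ be the group of all isometries of the vertex set of $X$, with the topology of pointwise convergence, and write $G_x$ for the stabiliser of $x$. In the next proof we produce isometries by gluing the local codes $\Code_n$ into a global code, in the style of Tanner \cite{Tan}.

\begin{lemma}\label{le:orbit}
If $x,y$ lie in a relator of $X$ of type $n$ and $d(x,y)<\frac12\gir B_n$, then $|G_xy|\ge q^{d(x,y)}$.
\end{lemma}

\begin{proof}
By invariance under deck transformations, each relator of $Y$ of type $m$ carries a well-defined copy of $\Code_m$, whose elements we call codewords. Let $\Code$ be the space of functions $E(Y)\to\Omega$ which restrict to a codeword on every relator. We first show that any codeword on a relator $\Theta^0\ni o$ of $Y$ extends to an element of $\Code$.

For a relator $\Theta$ of type $m$ put $P(\Theta)=\lambda\gir B_m$ and $h(\Theta)=d(o,\Theta)+2P(\Theta)$. Only finitely many relators have $h$ below a given bound, so we can list them with $\Theta^0$ first and the rest in order of non-decreasing $h$. Suppose that $\Theta'$ precedes $\Theta$ and $z\in\Theta\cap\Theta'$. A geodesic from $o$ to $z$ enters $\Theta$ at some vertex $u$ and $\Theta'$ at some vertex $u'$. By convexity its final segment, from the later of these vertices to $z$, lies in both relators. It is therefore shorter than both $P(\Theta)$ and $P(\Theta')$. If $|u|\ge|u'|$, Lemma~\ref{le:triangle}(ii) gives $|z|\le h(\Theta)$. If $|u'|>|u|$ then $\Theta'\ne\Theta^0$, and in the same way $|z|\le h(\Theta')\le h(\Theta)$. In both cases $d(u,z)=|z|-|u|\le2P(\Theta)$.

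By Lemma~\ref{le:triangle}(ii) again, $\Theta$ meets the union of its predecessors inside the ball of radius $3P(\Theta)$ about any one of its entry points. This ball in $\Theta$ is a tree to which Lemma~\ref{le:code}(i) applies. So whatever values have been assigned on the preceding relators, they extend to a codeword on $\Theta$. Induction gives the required element of $\Code$, where edges lying in no relator receive the value $0$.

Each $k\in\Code$ acts on words over $S\times\Omega$ by
\[
 (s_1,a_1)^{\epsilon_1}\cdots(s_j,a_j)^{\epsilon_j}\longmapsto
 (s_1,a_1+k(e_1))^{\epsilon_1}\cdots(s_j,a_j+k(e_j))^{\epsilon_j},
\]
where $\epsilon_i=\pm1$ and $e_1\cdots e_j$ is the path in $Y$ from $o$ labelled $s_1^{\epsilon_1}\cdots s_j^{\epsilon_j}$. Inserting a cancelling pair of letters into a word inserts a cancelling pair into its image. Inserting the label of a closed path in $(\Theta_m,c)$ inserts the label of the same path in $(\Theta_m,c+k\circ\iota)$, for a suitable label-preserving map $\iota:\Theta_m\to Y$. As $c+k\circ\iota\in\Code_m$, this is again a relation of $\Lambda$. So $k$ induces an involution of $\Lambda$ which fixes $o$ and preserves adjacency, that is, an element of $G_o$.

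To finish, translate so that $x=o$, and let $j=d(o,y)$. The geodesic from $o$ to $y$ lies in the given relator, and its $S$-label is read along a simple path starting at $o$ in a relator $\Theta^0$ of $Y$ of type $n$. By Lemma~\ref{le:code}(i) and the extension property, elements of $\Code$ take all $q^j$ possible values on this path. They send the geodesic to $q^j$ different paths starting at $o$. Each of these is non-backtracking, lies in a relator of type $n$ and is shorter than half its girth. By convexity each is the only geodesic between its endpoints, so the $q^j$ endpoints are distinct.
\end{proof}

\subsection{The Reduced $C^*$-algebra}

Exactness of $C^*_r(G)$ will follow from a form of the operator norm localisation of \cite{CTWY}, which here is required only for $G$-invariant operators.

\begin{proof}[Proof of Theorem~\ref{th:lc}]
The group $G$ is second countable and totally disconnected, and $K=G_o$ is a compact open subgroup. The left translations form a discrete copy of $\Lambda$ with $G=\Lambda K$. So $\Lambda$ is a cocompact lattice, and $G$ is compactly generated and unimodular.

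The graph $X$ contains isometric copies of the $\Theta_n$, which can be translated far apart. A coarse union of finite $4$-regular graphs with girth tending to infinity does not have property~(A) \cite{Wil}. Hence $\Lambda$ does not have property~(A), and $C^*_r(\Lambda)$ is not exact \cite{Oza}. Since closed subgroups of exact groups are exact \cite[Theorem 4.1]{KWb}, $G$ is not exact.

Let $C^*_r(G)$ act on $L^2(G)$ by right convolution. For an open normal subgroup $U$ of $K$ and an integer $R\ge1$, let $E_{U,R}$ be the space of convolutions by $U$-bi-invariant functions supported on $\{t\in G:|to|\le R\}$. These are finite-dimensional self-adjoint spaces, and their directed union is dense in $C^*_r(G)$. Fix $U$ and $R$. The operators in $E_{U,R}$ are supported on the subspace $\ell^2(G/U)$, and we regard them as acting there. For a set $Z$ of vertices let $\chi_Z$ be the projection onto the cosets $tU$ with $to\in Z$.

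Let $T\in M_k(E_{U,R})$ be self-adjoint, with $k$ arbitrary. It commutes with left translations, and $\chi_yT\chi_x=0$ if $d(x,y)>R$. A vector $\xi$ in the range of $\chi_o$ is fixed by $U$, because $U$ is normal in $K$. So for every $L\ge1$ the function $y\mapsto\|\chi_yT^L\xi\|$ is constant on $U$-orbits. As $|Uy|\ge|Ky|/[K:U]$, we obtain after translating that
\begin{equation}\label{eq:decay}
 \|\chi_yT^L\chi_x\|\le\Big(\frac{[K:U]}{|G_xy|}\Big)^{1/2}\|T^L\chi_o\| .
\end{equation}

Let $n\ge2R$ and put
\[
 r=n\delta_n,\quad M=\lfloor r/(2R)\rfloor,\quad L=2nr,\quad
 \mu=3\kappa^{2\delta_n+1},\quad\nu=\kappa^{4r+1}.
\]
By \eqref{eq:sparse}, Lemma~\ref{le:partition} applies with $\delta=\delta_n$, the large relators being those of type greater than $n$. Let $Z$ run over the resulting parts. A ball of radius $MR$ meets at most $\mu$ of them, so the Cauchy--Schwarz inequality at each vertex gives $\|T^M\xi\|^2\le\mu\sum_Z\|T^M\chi_Z\xi\|^2$ for every $\xi$. Since $L$ is even and $L\ge2M$, Jensen's inequality for the spectral measures of $T$ now yields
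\begin{equation}\label{eq:jensen}
 \|T\|^{2M}\le\mu\sup_Z\|\chi_ZT^{2M}\chi_Z\|\le\mu\sup_Z\|\chi_ZT^L\chi_Z\|^{2M/L}.
\end{equation}

We claim that every part satisfies
\begin{equation}\label{eq:part}
 \|\chi_ZT^L\chi_Z\|\le2\nu^2[K:U]^{1/2}\|T^L\chi_o\| .
\end{equation}
If $Z$ is within $4r$ of a vertex then $|Z|\le\nu$, and \eqref{eq:decay} gives the claim. Otherwise $Z$ is within $4r$ of a relator $\Theta$ of type $m>n$. For $x\in Z$ choose $\bar x\in\Theta$ with $d(x,\bar x)\le4r$. Suppose that $x,y\in Z$ and $\chi_yT^L\chi_x\ne0$. Then
\[
 j:=d(\bar x,\bar y)\le LR+8r<\tfrac12\gir B_m
\]
by \eqref{eq:sparse}. Lemma~\ref{le:orbit} and the general inequality $|G_uw|\le|G_uv|\,|G_vw|$ give
\[
 q^j\le|G_{\bar x}\bar y|\le|G_{\bar x}x|\,|G_xy|\,|G_y\bar y|\le\nu^2|G_xy| .
\]
As $\Theta$ is $4$-regular and isometrically embedded, a given $x$ has at most $4^j\nu$ partners $y$ with this value of $j$, and the same holds with $x$ and $y$ interchanged. Since $q\ge64$ we have $\sum_{j\ge0}4^jq^{-j/2}\le2$. Now \eqref{eq:part} follows from \eqref{eq:decay} and the Schur test.

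Let $D$ be the ball of radius $LR$ about $o$. Then $T^L\chi_o=(\chi_DT\chi_D)^L\chi_o$, so \eqref{eq:jensen} and \eqref{eq:part} give
\[
 \|T\|\le\mu^{1/(2M)}\big(2\nu^2[K:U]^{1/2}\big)^{1/L}\,\|\chi_DT\chi_D\| .
\]
The constant does not depend on $k$ or $T$, and its logarithm is $O(1/n)$. By the usual $2\times2$ matrix argument the inequality also holds when $T$ is not self-adjoint.

Choose $n$ so that the constant is at most $2$. Compression to the finite-dimensional space $\chi_D\ell^2(G/U)$ is a complete contraction $\phi$ from $C^*_r(G)$ to a matrix algebra, and $\|(\phi|_{E_{U,R}})\inv\|_\cb\le2$. By Wittstock's theorem this inverse extends to a map $\psi$ from the matrix algebra to $\Bd(L^2(G))$ with $\|\psi\|_\cb\le2$. The composition $\psi\phi$ is the identity on $E_{U,R}$. Letting $U$ and $R$ vary, Lemma~\ref{le:crit} shows that $C^*_r(G)$ is exact.
\end{proof}

\begin{corollary}
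The implications (ii)$\implies$(i) and (iii)$\implies$(ii) of Theorem~\ref{th:main} both fail for the group $G$ of Theorem~\ref{th:lc}. More precisely:
\begin{enumerate}[i.]
\item $\CC\rtimes_rG$ is exact, but no bounded net of Schur multipliers $G\times G\to\CC$ supported on strips converges to $1$ uniformly on strips;
\item $C(G/\Lambda)$ and $C^*_r(G)$ are exact, but $C(G/\Lambda)\rtimes_rG$ is not.
\end{enumerate}
\end{corollary}

\begin{proof}
Restricting a net as in (i) to $\Lambda\times\Lambda$ would make $C^*_r(\Lambda)$ exact, by Theorem~\ref{th:main}. The crossed product in (ii) is Morita equivalent to $C^*_r(\Lambda)$.
\end{proof}

We have not addressed the other approximation property studied in \cite{MT}, the strong operator approximation property.

\begin{questions}
\begin{enumerate}
\item Does its characterisation by Herz--Schur multipliers \cite[Theorem 4.4]{MT} extend to \'etale groupoids?
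\item Does the algebra $C^*_r(G)$ of Theorem~\ref{th:lc} have this property?
\end{enumerate}
\end{questions}

\end{document}
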